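\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tr}{\mathsf T}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Bounded Degree Grassmannian Posets\\ with Arbitrarily Good Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaufman and Tessler \cite{KT} constructed bounded degree Grassmannian posets over $\F_q$ with local spectral expansion $\frac{q-1}{q}+o(1)$. We replace this constant by an arbitrary $\lambda>0$, for every $q$ and every rank. This proves the conjecture of Dikstein, Dinur, Filmus and Harsha \cite{DDFH} on sparse expanding subposets of the Grassmannian. Our posets are explicit, have uniform weights at every level, and contain all but a $\lambda$ fraction of the points of the ambient projective space.

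In rank two we also construct such posets in which the number of points is polynomial in the dimension of their span. They give three dimensional Cayley complexes over $\F_2^r$ with degree polynomial in $r$ and arbitrarily good local spectral expansion. Such complexes were previously known in dimension two \cite{M}.
\end{abstract}

\section{Introduction}

The complete simplicial complex has bounded degree subcomplexes whose links are arbitrarily good expanders. Is the same true for the poset of subspaces of $\F_q^r$? Dikstein, Dinur, Filmus and Harsha conjectured that it is, for every field, rank and expansion parameter \cite[Section 8.4]{DDFH}. They also asked for examples in which the weights of the points and of the top elements are uniform.

The difficulty is that every line of the poset imposes linear relations on its points. Good expansion requires many more lines than points, so these relations must be highly dependent. In this work the dependencies come from matrix multiplication. If $Y$ is a linear space of matrices in which all products vanish, then $1+Y$ is both a group and an affine space, and its cosets are affine spaces as well. We show that one finite expanding family of such spaces generates infinitely many Grassmannian posets with the same local structure, and we construct such a family in every dimension.

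\subsection{Grassmannian posets and their expansion}

A \emph{Grassmannian poset of rank $d$} is a nonempty family $P$ of subspaces of a finite $\F_q$-space, closed under taking subspaces, whose maximal members have dimension $d+1$. We write $P(j)$ for the set of members of dimension $j+1$. Members of $P(0)$ are \emph{points} and members of $P(d)$ are \emph{top elements}. The \emph{degree} of $P$ is the largest number of top elements containing one point. For fixed $q,d$, it bounds the number of members above any nonzero member.

Following \cite{KT}, $P$ is a \emph{two-sided $[\nu,\lambda]$-local spectral expander}, where $\lambda<1$, if the nontrivial eigenvalues of the adjacency operators of $P$ and of all its links lie in $[\nu,\lambda]$. These operators are described in Section \ref{sec:posets}.

\subsection{Bounded degree expanding posets of every rank}

Kaufman and Tessler \cite[Section 6]{KT} obtained bounded degree posets of every rank from Ramanujan complexes, with eigenvalues in $[-\frac1q,\frac{q-1}{q}+o(1)]$. The value $\frac{q-1}q$ is a fixed point of their trickling down map, so their bound does not improve in lower links, and they left smaller parameters open. Golowich \cite{G}, and then Dikstein, Liu and Wigderson \cite{DLW}, constructed sparse posets over $\F_2$ with arbitrarily good expansion, but their degrees grow with the number of points. The recent work of Mao \cite{M} gives, in the present language, posets of rank one and logarithmic degree. Our main result has bounded degree and arbitrarily good expansion together.

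\begin{thm}[For the formal statement see Theorem \ref{thm:main} and Corollary \ref{cor:conj}]\label{thm:intro1}
For every prime power $q$, every $d\ge2$ and every $0<\lambda\le\frac12$ there is a constant $D$ with the following property. For every $r$ in an infinite arithmetic progression there is an explicit Grassmannian poset of rank $d$ in $\F_q^r$, of degree at most $D$, which is a two-sided $[-\lambda,\lambda]$-local spectral expander. Its weights are uniform at every level, and it contains at least a $1-\lambda$ fraction of the one dimensional subspaces of $\F_q^r$.
\end{thm}

Rank one is obtained by taking skeletons. If only the upper bound $\lambda$ on the eigenvalues is required, then the degree can be taken to be polynomial in $1/\lambda$, for fixed $q,d$.

\paragraph{Implications for global expansion.} By the local to global theorems of \cite{KT}, these posets are $\lambda$-eposets in the sense of \cite{DDFH}. Theorem \ref{thm:intro1} therefore proves their conjecture and answers their question on uniform weights. It also supplies bounded degree examples for results that assume strong expansion of a Grassmannian poset, such as the agreement theorems of Kaufman and Pham \cite{KP}.

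\subsection{Posets with a large span}

A Grassmannian poset of rank $d$ spanning $\F_2^r$ defines a Cayley complex of dimension $d+1$ on $\F_2^r$, of vertex degree $|P(0)|$ \cite{G}. For this purpose one wants few points in terms of $r$. With arbitrarily good expansion, the known bounds are $|P(0)|\le 2^{r^\delta}$, for every $\delta>0$ and every rank \cite{DLW}, and $|P(0)|\le r^{O(\log(1/\lambda))}$ in rank one \cite{M}. We obtain the latter bound in rank two, and with bounded degree.

\begin{thm}[For the formal statement see Theorem \ref{thm:span}]\label{thm:intro2}
For every prime power $q$ and $0<\lambda\le\frac12$, and for infinitely many $r$, there is a Grassmannian poset of rank two which spans $\F_q^r$, has at most $r^{O(\log(q/\lambda))}$ points, has degree $(q/\lambda)^{O(1)}$, and is a two-sided $[-\lambda,\lambda]$-local spectral expander.
\end{thm}

\paragraph{Implications for Cayley complexes.} Mao asks, for each dimension $c\ge3$, for Cayley complexes over $\F_2^r$ of polynomial degree whose codimension two links have any prescribed expansion $\lambda<1/c$. Corollary \ref{cor:cayley} provides them for $c=3$. Their two dimensional skeletons have boundedly many triangles on each edge, compared with $O_\lambda(\log r)$ in \cite{M}.

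We do not obtain a large span in higher rank. The span in Theorem \ref{thm:intro1} has dimension logarithmic in $|P(0)|$, which is smaller than in \cite{KT,G,DLW}, and we leave Mao's question open for $c\ge4$.

\subsection{Origins of the methods}

Matrix groups over $F[t]/(t^m)$ with generators of low degree in $t$ underlie the coset complexes of Kaufman and Oppenheim \cite{KO}. Dinur, Liu and Zhang \cite{DLZ} used the fact that cosets of root subgroups are affine lines, and Li \cite{L} used cosets of higher dimension. The matrices of Section \ref{sec:family} are a square zero version of the low rank matrices with Hadamard encoded coefficients in \cite{G,DLW}. We analyze them differently, by estimating angles between subgroups in the sense of \cite{DJ} along a chain of stabilizers.

Two further ideas appear, in rank one, in \cite{M}. The first is to pass from affine lines over a large field to linear relations over a small field, at the cost of a tensor product with a complete graph. The second is to obtain many functions which are affine on lines from minors under rank one updates. In Section \ref{sec:span} we use Pfaffians instead, on a nonabelian group. The matrix to which we apply them is a truncation of the classical coordinate matrix on a loop Grassmannian; see \cite{PS}.

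\subsection{Plan of the paper}
Section \ref{sec:posets} describes links and states the results we need from \cite{KT}. Section \ref{sec:SZ} introduces Property SZ, proves the localization it provides, and deduces expansion. Section \ref{sec:family} verifies this property in every dimension, and Section \ref{sec:main} proves Theorem \ref{thm:intro1}. Section \ref{sec:span}, which relies only on Sections \ref{sec:posets} and \ref{sec:SZ}, proves Theorem \ref{thm:intro2}.

\section{Grassmannian posets: links and local to global tools}\label{sec:posets}

\subsection{Symmetric pairs}
A \emph{symmetric pair} is a pair $(X_1,X_2)$ of random elements of a finite set which has the same law as $(X_2,X_1)$. Its operator $f\mapsto\E[f(X_2)\mid X_1=\cdot\,]$ is self adjoint. The eigenvalues on functions of mean zero are called \emph{nontrivial}. We say that the pair \emph{has spectrum in} $[\nu,\mu]$ if they lie in this interval, that is, if
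\[\nu\,\E f(X_1)^2\le\E f(X_1)f(X_2)\le\mu\,\E f(X_1)^2\qquad\text{whenever }\E f(X_1)=0.\]

\begin{obs}\label{obs:pairs}
If $(X_1,X_2)$ has spectrum in $[\nu,\mu]$, then so does $(\psi(X_1),\psi(X_2))$, for any map $\psi$. If $(Z_1,Z_2)$ is a symmetric pair independent of $(X_1,X_2)$, then the operator of $((X_1,Z_1),(X_2,Z_2))$ is the tensor product of the two operators.
\end{obs}

\subsection{Weights and links}
We always use the standard weight scheme of \cite{KT} with uniform top weights. Thus the weight of a member is the probability that it occurs in a uniform complete flag of a uniform top element.

Let $S\in P(j)$, $-1\le j\le d-2$. A \emph{completion} of $S$ is a tuple of vectors $(s_1,\dots,s_{d-j})$ which spans, together with $S$, a top element. Every top element above $S$ arises from the same number of completions. Hence, for a uniform completion, the spaces $S+\F_qs_1+\dots+\F_qs_i$ are distributed as the random flag conditioned on passing through $S$. The \emph{adjacency operator of the link of $S$} is therefore the operator of the symmetric pair
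\begin{equation}\label{eq:link}
(S+\F_qs_1,\ S+\F_qs_2).
\end{equation}
For $S=0$ it is the adjacency operator of $P$. A link is \emph{connected} if this walk is irreducible, or equivalently, if $1$ is not a nontrivial eigenvalue.

Let $U_j$ be the operator which averages a function on $P(j)$ over the hyperplanes of a member of $P(j+1)$, and let $D_{j+1}$ be its adjoint. We use the following two results.

\begin{thm}[{\cite[Sections 5 and 4]{KT}}]\label{thm:KT}
Let $P$ be a Grassmannian poset of rank $d\ge2$ over $\F_q$.
\begin{enumerate}
\item Suppose that $P$ and its links are connected, and that the nontrivial eigenvalues of the links of points lie in $[\nu,\mu]$, $\mu<1$. Then those of $P$ lie in $\big[\frac{\nu}{q(1-\nu)},\frac{\mu}{q(1-\mu)}\big]$.
\item If $P$ is a two-sided $[-\lambda,\lambda]$-local spectral expander, then it is a $\lambda$-eposet: for $0\le j<d$,
\[\|D_{j+1}U_j-r_j\,\mathrm{Id}-(1-r_j)U_{j-1}D_j\|\le\lambda,\qquad r_j=\tfrac{q-1}{q^{j+2}-1}.\]
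\end{enumerate}
\end{thm}

Weights, degrees and spectra depend only on the abstract poset. We may thus change the ambient space by means of the following observation.

\begin{obs}\label{obs:embed}
Let $\Psi$ be an injective map from $\bigcup_{S\in P}S$ to an $\F_q$-space, which is linear on each $S\in P$. Then $\{\Psi(S):S\in P\}$ is a Grassmannian poset isomorphic to $P$.
\end{obs}

\section{The Square Zero Property and its consequences}\label{sec:SZ}

Fix $d\ge2$ and finite fields $\F_q\subset K\subseteq F$, and write
\[|K|=k=q^\kappa,\qquad |F|=Q,\qquad W=K^d.\]
We always assume $\kappa\ge d+1$. Scalars are identified with scalar matrices.

\subsection{The Square Zero Property}
Let $x:W\to M_n(F)$ be an injective $K$-linear map, and let $H$ be a subgroup of $\GL_n(F)$. Put $x^h(w)=hx(w)h^{-1}$. For a $K$-subspace $T\subseteq W$, let $H_T$ be the centralizer of $x(T)$ in $H$.

\begin{definition}\label{def:SZ}
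The pair $(x,H)$ has Property SZ with parameter $\eps$ if the following hold.
\begin{enumerate}
\item \textbf{SZ.1} $x(w)x(w')=0$ for all $w,w'\in W$.
\item \textbf{SZ.2} For every $\sigma\in\GL(W)$ there is $h\in H$ with $x^h=x\circ\sigma$.
\item \textbf{SZ.3} For every subspace $T\subset W$ and all $w_1,w_2\in W$ independent modulo $T$, the pair $(x^h(w_1),x^h(w_2))$, with $h$ uniform in $H_T$, has spectrum in $[-\eps,\eps]$.
\end{enumerate}
\end{definition}

The pair in SZ.3 is symmetric, by SZ.2 for a map $\sigma$ which fixes $T$ pointwise and exchanges $w_1,w_2$. Let $\Y=\{x^h(W):h\in H\}$. Again by SZ.2,
\begin{equation}\label{eq:iso}
\text{every $K$-linear isomorphism $W\to Y$, $Y\in\Y$, equals $x^h$ for some $h\in H$.}
\end{equation}

\subsection{The construction}
Let $m\ge2$ and $R=F[t]/(t^m)$. Let $G\le\GL_n(R)$ be generated by the matrices $1+ty$, for $y\in Y\in\Y$, and put $\tG=K^\times G$. A \emph{flat} is a $K$-space of the form
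\[g(K+tY)\subset M_n(R),\qquad g\in G,\ Y\in\Y.\]
It has dimension $d+1$ over $K$. The constant term of an element $s$ of a flat is a scalar, which we denote by $\varphi(s)\in K$. A tuple $s_0,\dots,s_j$ is \emph{admissible} if it lies in one flat, the $s_i$ are independent over $K$, and the $\varphi(s_i)$ are independent over $\F_q$.

\begin{definition}
$P=P_m(x,H)$ is the family of the $\F_q$-spans of admissible tuples, including the empty tuple.
\end{definition}

Left multiplication by $\tG$ and conjugation by $H$ preserve flats and admissibility, so they are automorphisms of $P$.

\begin{lemma}\label{lem:basic}
Assume SZ.1. Then $P$ is a connected Grassmannian poset of rank $d$, and the union of its members is $\tG\cup\{0\}$. The flats containing $1$ are exactly the spaces $K+tY$, $Y\in\Y$.
\end{lemma}
\begin{proof}
Admissibility is preserved by a change of basis over $\F_q$ and by taking subtuples, so $P$ is closed under subspaces. Let $s_0,\dots,s_j$ be admissible, $j<d$. The vectors of its flat which fail to extend it form the union of two subspaces, the $K$-span of the $s_i$ and the preimage under $\varphi$ of $\sum\F_q\varphi(s_i)$. Both are proper, the second because $\kappa\ge d+1$. A group is not a union of two proper subgroups, so the tuple extends. Thus $P$ has rank $d$.

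By SZ.1, $K+tY$ is a ring, and its units are the elements $\alpha(1+ty)$ with $\alpha\neq0$. These lie in $\tG$. A nonzero vector in a member of $P$ has $\varphi\ne0$, hence lies in $\tG$. Conversely, each element of $\tG$ is admissible by itself. If $1\in g(K+tY)$, then $g^{-1}$ is a unit of $K+tY$, and so $g(K+tY)=K+tY$.

It remains to prove connectivity. For $g\in\tG$, $0\ne y\in Y\in\Y$ and $\beta\in K\setminus\F_q$, the pair $g,\beta g(1+ty)$ is admissible. A second such move, with $-y$ and $\beta'\in K\setminus\F_q$, leads to $\beta\beta'g$. Every $\gamma\in K^\times$ is such a product $\beta\beta'$: choose $\beta\notin\F_q\cup\F_q\gamma$. Hence the component of $g$ contains $K^\times g$ and all the $g(1+ty)$, and therefore all of $\tG$.
\end{proof}

\subsection{Localization and expansion}
The next proposition shows that the links of nonzero members do not depend on $m$.

\begin{prop}\label{prop:local}
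Assume SZ.1 and SZ.2, and let $S\in P(j)$, $j\ge0$. After applying an automorphism of $P$, we have $1\in S$, and the $K$-span of $S$ is $K+tx(T)$ for a subspace $T\subseteq W$ of dimension $j$. Let $w_1,\dots,w_{d-j}$ be a basis of $W$ modulo $T$. The completions of $S$ are then exactly the tuples $(\alpha_i+ty_i)_{i=1}^{d-j}$ such that
\begin{enumerate}
\item the $\alpha_i\in K$ are independent over $\F_q$ modulo $\varphi(S)$;
\item $(y_i)_i=(x^h(w_i))_i$ for some $h\in H_T$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:basic}, a left multiplication brings $1$ into $S$, and then every flat containing $S$ has the form $K+tY$. So the $K$-span of $S$ is $K+tY_0$, where $Y_0$ is a $j$-dimensional subspace of some $x^h(W)$. Conjugating by $h^{-1}$ gives the first claim.

A completion must now lie in a flat $K+tY$ with $x(T)\subseteq Y$. Vectors $\alpha_i+ty_i$ in this flat extend a basis of $S$ to an admissible tuple exactly when item 1 holds and the $y_i$ are a basis of $Y$ modulo $x(T)$. In that case the map which agrees with $x$ on $T$ and sends $w_i$ to $y_i$ is an isomorphism $W\to Y$, and \eqref{eq:iso} gives item 2. Conversely, if item 2 holds, the $y_i$ are a basis of $Y=x^h(W)$ modulo $x(T)$.
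\end{proof}

\begin{thm}\label{thm:SZ}
Suppose that $(x,H)$ has Property SZ with parameter $\eps\le\frac12$, and put $\eta=\max\{\eps,q^{d-\kappa}\}$. Then for every $m\ge2$, $P_m(x,H)$ is a two-sided $[-\eta,\eps]$-local spectral expander of degree at most $k^d|H|$, with uniform weights at every level.
\end{thm}
\begin{proof}
By Proposition \ref{prop:local}, for $j\geq 0$ the number of completions of $S\in P(j)$ is
\[[H_T:H_W]\prod_{i=j+1}^{d}(k-q^i)\le k^d|H|.\]
It depends only on $j$, since by SZ.2 the groups $H_T$ with $\dim T=j$ are conjugate. This gives the degree bound and the uniformity.

Let $0\le j\le d-2$ and take a uniform completion. By the same proposition, $(\alpha_1,\alpha_2)$ and $(y_1,y_2)$ are independent, and the latter is the pair of SZ.3. The walk $\alpha_1\to\alpha_2$ chooses a uniform one dimensional subspace of $K/\varphi(S)$ other than the one spanned by $\alpha_1$, and then a uniform element of $K$ whose image spans it. The number of these subspaces is $p=(q^{\kappa-j-1}-1)/(q-1)$. So the nontrivial eigenvalues of this walk belong to $\{0,-\frac1{p-1}\}$, where $p-1\ge q^{\kappa-j-2}\ge q^{\kappa-d}$.

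By Observation \ref{obs:pairs}, the pair $(\alpha_1+ty_1,\alpha_2+ty_2)$ has spectrum in $[-\eta,\eps]$, and hence so does the pair \eqref{eq:link}. In particular the link of $S$ is connected. Finally, $P$ is connected by Lemma \ref{lem:basic}. Since $q(1-\eps)\ge1$, Theorem \ref{thm:KT}(1) gives the same interval for $S=0$.
\end{proof}

\section{A square zero family in every dimension}\label{sec:family}

Let $(\ell_i)_{i\in I}$ be representatives of the nonzero $K$-linear forms on $W$, up to scalars. Let $I'=\{i':i\in I\}$ be a second copy of $I$. We index the coordinates of $F^n$ by $I\sqcup I'\sqcup\{*\}$, so that
\begin{equation}\label{eq:n}
n=2\,\frac{k^d-1}{k-1}+1.
\end{equation}
Write $e_a$ for the basis vectors, $F^A$ for the span of $\{e_a:a\in A\}$, and $E_{ab}=e_ae_b^\tr$. Define
\begin{equation}\label{eq:x}
x(w)=\sum_{i\in I}\ell_i(w)E_{ii'},\qquad H=\GL_n(F).
\end{equation}

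\begin{thm}\label{thm:family}
The pair \eqref{eq:x} has Property SZ with parameter $n\sqrt{2/Q}$.
\end{thm}

Since $n$ does not depend on $F$, this parameter can be made arbitrarily small. To prove the theorem we describe the groups $H_T$, and then compare their averaging operators.

\subsection{The centralizers}
For a subspace $T\subseteq W$ let $I_T=\{i:\ell_i|_T\ne0\}$. Partition $I_T$ into \emph{$T$-classes}, two indices being in the same class when their forms are proportional on $T$. Each class has $k^{d-\dim T}$ elements. For $A,B\subseteq I$ put
\[\Gamma(A,B)=\{h\in H:\ he_a=e_a\ \ \forall a\in A,\quad e_{b'}^\tr h=e_{b'}^\tr\ \ \forall b\in B\}.\]

\begin{lemma}\label{lem:cent}
\begin{enumerate}
\item Every $h\in H_T$ preserves $F^{I_T}$. Restriction to this space maps $H_T$ onto $\prod_C\GL(F^C)$, the product being over the $T$-classes, with kernel $\Gamma(I_T,I_T)$.
\item If $a\in I\setminus I_T$, then $H_T$ contains the group $1+FE_{*a}$.
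\item If $a\ne b$ are in the same $T$-class, and $\ell_a=c\ell_b$ on $T$, then $H_T$ contains the group
\[X_{ab}(T)=1+F(cE_{ab}+E_{a'b'}).\]
\end{enumerate}
The groups in items 2 and 3 have order $Q$.
\end{lemma}
\begin{proof}
Let $\iota,\iota'$ be the matrices with columns $(e_i)_{i\in I_T}$ and $(e_{i'})_{i\in I_T}$. For $w\in T$ we have $x(w)=\iota\Delta(w)(\iota')^\tr$, where $\Delta(w)$ is diagonal with entries $\ell_i(w)$. An element $h\in H_T$ preserves the sum of the column spaces of these matrices, and, acting on the right, the sum of their row spaces. So $h\iota=\iota u$ and $(\iota')^\tr h=u'(\iota')^\tr$ for invertible $u,u'$. An invertible $h$ satisfying these two identities lies in $H_T$ exactly when $u\Delta(w)=\Delta(w)u'$ for all $w\in T$, that is, when
\[u_{ab}\,\ell_b=u'_{ab}\,\ell_a\quad\text{on }T,\qquad a,b\in I_T.\]
For $a,b$ in different classes this forces $u_{ab}=u'_{ab}=0$. On a class $C$, all the $\Delta(w)$ are multiples of one invertible matrix $\Delta_C$, and the condition reads $u'_C=\Delta_C^{-1}u_C\Delta_C$. Thus every invertible block diagonal $u$ occurs, and $u=1$ implies $u'=1$. This proves item 1.

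In item 2, both products of $E_{*a}$ with $x(w)$, $w\in T$, vanish. In item 3, both products of $cE_{ab}+E_{a'b'}$ with $x(w)$ equal $\ell_a(w)E_{ab'}$. Each of the two matrices is nonzero and has square zero, which gives the groups and their orders.
\end{proof}

\subsection{Chains of stabilizers}
Fix an orthogonal representation of a finite group. For a subgroup $M$, let $\Pi_M$ be the average of its elements in this representation, which is the orthogonal projection on the $M$-invariant vectors.

\begin{definition}
Let $L$ and $M\subset M'$ be subgroups. The inclusion $M\subset M'$ is an \emph{$L$-step} if $M$ is the stabilizer of a point $\omega$ in a transitive $M'$-set $\Omega$, and there are an $M$-orbit $\Omega'\subset\Omega$ and a subgroup $X\le L\cap M'$ of order $Q$ such that
\[|\Omega\setminus\Omega'|\le|\Omega'|/Q,\qquad \xi\omega\in\Omega'\quad\text{for all }\xi\in X\setminus\{1\}.\]
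\end{definition}

\begin{lemma}\label{lem:step}
If $M'$ is reached from $M$ by $p$ successive $L$-steps, then $\|\Pi_M\Pi_L-\Pi_{M'}\Pi_L\|\le p\sqrt{2/Q}$.
\end{lemma}
\begin{proof}
It suffices to treat one step. The set $Z=\{g\in M':g\omega\in\Omega'\}$ equals $M\xi M$ for every $\xi\in X\setminus\{1\}$, so $\Pi_M\xi\Pi_M$ is the average over $Z$. Also $|M'\setminus Z|\le|Z|/Q$. If $\Pi_{M'}v=0$, then $\sum_{g\in Z}gv=-\sum_{g\in M'\setminus Z}gv$, and so $\|\Pi_M\xi\Pi_Mv\|\le\|v\|/Q$. Adding the term $\xi=1$, we obtain
\[\|\Pi_X\Pi_Mv\|^2=\frac1Q\sum_{\xi\in X}\langle\Pi_M\xi\Pi_Mv,v\rangle\le\frac2Q\|v\|^2.\]
On $M'$-invariant vectors $\Pi_X\Pi_M$ is the identity. Thus $\|\Pi_X\Pi_M-\Pi_{M'}\|\le\sqrt{2/Q}$. Take adjoints, multiply by $\Pi_L$ on the right, and use $\Pi_X\Pi_L=\Pi_L$.
\end{proof}

\begin{prop}\label{prop:angle}
Let $w_1,w_2$ be independent modulo $T$, and put $T_i=T+Kw_i$. In every orthogonal representation of $H_T$,
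\[\|\Pi_{H_{T_1}}\Pi_{H_{T_2}}-\Pi_{H_T}\|\le n\sqrt{2/Q}.\]
\end{prop}
\begin{proof}
Write $H_1=H_{T_1}$, $L=H_{T_2}$, $I_0=I_T$, $I_1=I_{T_1}$, $I_2=I_{T_2}$, $\Gamma_i=\Gamma(I_i,I_i)$ and $X_{ab}=X_{ab}(T_2)$. Let $\pi$ be the restriction map of Lemma \ref{lem:cent} for $T$. Its kernel is $\Gamma_0$, so $H_1\Gamma_0$ is a group. We construct two chains of $L$-steps.

\medskip\noindent\emph{From $\Gamma_1$ to $\Gamma_0$.}
Choose $b\in I_2\setminus I_1$, which is possible because $w_2\notin T_1$. The set $I_2\setminus I_0$ is a single $T_2$-class, since $T$ is a hyperplane of $T_2$. Let $A,B$ be sets between $I_0$ and $I_1$, and let $a\in A\setminus I_0$. We claim that
\[M=\Gamma(A,B)\subset M'=\Gamma(A\setminus\{a\},B)\]
is an $L$-step.

Let $V$ be the span of all basis vectors other than $e_{i'}$, $i\in B$. Both groups preserve $V$. They induce on it all the automorphisms which fix $F^A$, respectively $F^{A\setminus\{a\}}$, pointwise. So we may take
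\[\omega=e_a,\qquad\Omega=V\setminus F^{A\setminus\{a\}},\qquad\Omega'=V\setminus F^A.\]
Here $|\Omega\setminus\Omega'|=Q^{|A|}-Q^{|A|-1}$, while $|\Omega'|\ge Q^{|A|+1}-Q^{|A|}$ because $e_*\in V$.

If $a\notin I_2$, take $X=1+FE_{*a}$. If $a\in I_2$, then $a,b$ are distinct members of one $T_2$-class, and we take $X=X_{ba}$. In both cases $X\le L$. Its elements differ from $1$ only in the columns $a,a'$ and only in the rows $*,b,b'$. Since $b\notin B$, this gives $X\le M'$. A nonidentity element of $X$ sends $e_a$ to $e_a+\beta e_*$ or to $e_a+\beta e_b$, with $\beta\ne0$. Since $b\notin A$, this vector is in $\Omega'$. The claim follows.

Let $\rho$ be the permutation matrix exchanging each $i$ with $i'$. As $\rho x(w)^\tr\rho=x(w)$, the automorphism $h\mapsto\rho(h^\tr)^{-1}\rho$ preserves $H_T$ and $L$. It exchanges $\Gamma(A,B)$ and $\Gamma(B,A)$. Hence removing an element of $B\setminus I_0$ from $B$ is an $L$-step as well. Altogether, $\Gamma_0$ is reached from $\Gamma_1$ in $2|I_1\setminus I_0|$ steps.

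\medskip\noindent\emph{From a subgroup of $H_1\Gamma_0$ to $H_T$.}
Every $T$-class $C$ is a union of $T_1$-classes, and also a union of $T_2$-classes. Each of the former meets each of the latter. Indeed, given $i,j\in C$, rescale $\ell_j$ to agree with $\ell_i$ on $T$. Since $T_1\cap T_2=T$, some form on $W$ agrees with $\ell_i$ on $T_1$ and with the rescaled $\ell_j$ on $T_2$.

For subsets $D_C\subseteq C$, one for each $T$-class, consider the group
\begin{equation}\label{eq:MD}
\pi^{-1}\Big(\prod_C\GL(F^{D_C})\Big),
\end{equation}
where $\GL(F^{D_C})$ fixes the remaining basis vectors. We start by choosing each $D_C$ to be a $T_1$-class. Then $|D_C|\ge k\ge2$, and the resulting group $M_0$ lies in $H_1\Gamma_0$, by Lemma \ref{lem:cent}(1) for $T_1$. We enlarge the sets one index at a time, until \eqref{eq:MD} becomes $H_T$.

Suppose that $a\in C\setminus D$ is to be added to $D=D_C$. As $D$ contains a $T_1$-class, some $i\in D$ is in the $T_2$-class of $a$. Consider
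\[\GL(F^D)\ \subset\ N=\{u\in\GL(F^{D\cup\{a\}}):ue_a=e_a\}\ \subset\ \GL(F^{D\cup\{a\}}).\]
Leave the other factors of \eqref{eq:MD} unchanged and take preimages under $\pi$. We check that both inclusions become $L$-steps, the groups acting through this factor.
\begin{itemize}
\item $\GL(F^D)$ is the stabilizer in $N$ of the row vector $\omega=e_a^\tr$, for the action $\omega\mapsto\omega u^{-1}$. The orbit $\Omega$ consists of the $Q^{|D|}$ row vectors on $D\cup\{a\}$ whose $a$-coordinate is $1$. The set $\Omega'=\Omega\setminus\{\omega\}$ is one $\GL(F^D)$-orbit, of size at least $Q^2-1\ge Q$. Take $X=X_{ai}$. Its image $1+FE_{ai}$ lies in $N$, and its nonidentity elements move $\omega$.
\item $N$ is the stabilizer of $\omega=e_a$ in $\Omega=F^{D\cup\{a\}}\setminus\{0\}$. The set $\Omega'=\Omega\setminus Fe_a$ is one $N$-orbit. It has at least $Q^2-Q$ elements and its complement has $Q-1$. Take $X=X_{ia}$, whose nonidentity elements send $e_a$ to $e_a+\beta e_i$, $\beta\ne0$.
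\end{itemize}
So $H_T$ is reached from $M_0$ in at most $2|I_0|$ steps. When $T=0$ this chain is empty.

\medskip
We now combine the chains. Since $\Gamma_1\le H_1$ and $M_0\le H_1\Gamma_0$, we have
\[\Pi_{H_1}\Pi_{\Gamma_1}=\Pi_{H_1},\qquad\Pi_{H_1}\Pi_{\Gamma_0}=\Pi_{H_1\Gamma_0}=\Pi_{H_1\Gamma_0}\Pi_{M_0}.\]
Therefore
\[\Pi_{H_1}\Pi_L-\Pi_{H_T}=\Pi_{H_1}(\Pi_{\Gamma_1}\Pi_L-\Pi_{\Gamma_0}\Pi_L)+\Pi_{H_1\Gamma_0}(\Pi_{M_0}\Pi_L-\Pi_{H_T}\Pi_L).\]
The total number of steps is at most $2|I_1|<n$, and Lemma \ref{lem:step} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
The map $x$ is injective, and SZ.1 holds because $I\cap I'=\emptyset$. For SZ.2, write $\ell_i\circ\sigma=c_i\ell_{\tau(i)}$, with $c_i\in K^\times$ and $\tau$ a permutation of $I$. The matrix $h$ given by $he_{\tau(i)}=c_ie_i$, $he_{\tau(i)'}=e_{i'}$ and $he_*=e_*$ satisfies $x^h=x\circ\sigma$.

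For SZ.3, let $f$ have mean zero and put $f_i(h)=f(x^h(w_i))$. In the right regular representation of $H_T$, the function $f_i$ is $H_{T_i}$-invariant and orthogonal to the constants. By Proposition \ref{prop:angle},
\[|\langle f_1,f_2\rangle|=|\langle f_1,(\Pi_{H_{T_1}}\Pi_{H_{T_2}}-\Pi_{H_T})f_2\rangle|\le n\sqrt{2/Q}\,\|f_1\|\|f_2\|.\qedhere\]
\end{proof}

\section{A bounded degree sparsification of the Grassmannian}\label{sec:main}

It remains to determine the points of the poset obtained from \eqref{eq:x}.

\begin{lemma}\label{lem:group}
For the pair \eqref{eq:x}, $G=\{g\in\mathrm{SL}_n(R):g\equiv1\bmod t\}$.
\end{lemma}
\begin{proof}
The generators belong to the right hand side. For $1\le j<m$, let $\mathfrak g_j$ be the additive group of all $u\in M_n(F)$ such that some element of $G$ is congruent to $1+t^ju$ modulo $t^{j+1}$. A matrix of determinant one with this expansion has $u\in\mathfrak{sl}_n(F)$. By successive approximation, it suffices to show that $\mathfrak g_j=\mathfrak{sl}_n(F)$ for all $j$.

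The group $\mathfrak g_1$ is invariant under conjugation and contains $x(W)$. Choose $i,w$ with $\ell_i(w)\ne0$. Let $h$ multiply $e_i$ by $\beta\ne0,1$ and fix the other basis vectors. Then $x^h(w)-x(w)$ is a nonzero multiple of $E_{ii'}$. So $\mathfrak g_1$ contains all matrices of rank one and square zero, as these are conjugate. They include all multiples of $E_{ab}$ and of $(e_a+e_b)(e_a-e_b)^\tr$, $a\ne b$, and hence generate $\mathfrak{sl}_n(F)$ additively.

Group commutators give $[\mathfrak g_j,\mathfrak g_1]\subseteq\mathfrak g_{j+1}$. Since $n\geq3$, the claim follows by induction from $[\beta E_{ac},E_{cb}]=\beta E_{ab}$ and $[\beta E_{ab},E_{ba}]=\beta(E_{aa}-E_{bb})$, for distinct $a,b,c$.
\end{proof}

\begin{thm}\label{thm:main}
Let $q$ be a prime power, $d\ge2$, $\kappa\ge d+1$ and $0<\lambda\le\frac12$. Put $k=q^\kappa$, define $n$ by \eqref{eq:n}, and let $Q$ be the least power of $k$ with $Q\ge2n^2/\lambda^2$. For every $m\ge2$ there is a Grassmannian poset of rank $d$ in $\F_q^r$, where $r=\kappa+(n^2-1)(m-1)\log_qQ$, with the following properties.
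\begin{enumerate}
\item Its points are exactly the one dimensional subspaces not contained in a fixed subspace of codimension $\kappa$.
\item Its degree is at most $k^dQ^{n^2}$, and its weights are uniform at every level.
\item It is a two-sided $[-\max\{\lambda,q^{d-\kappa}\},\lambda]$-local spectral expander.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorems \ref{thm:family} and \ref{thm:SZ}, the poset $P_m(x,H)$ satisfies items 2 and 3. Consider the linear map
\[\Psi:K+tM_n(R)\longrightarrow K\oplus(tR)^{n^2-1}\cong\F_q^r\]
which records $\varphi(s)$ and all entries of $s-\varphi(s)$ other than the $(*,*)$ entry. By Lemma \ref{lem:group}, $\tG$ consists of those $s$ for which $\varphi(s)\ne0$ and $\det s=\varphi(s)^n$. Given $\Psi(s)$, with $\varphi(s)=\alpha\ne0$, the last equation has the form $us_{**}+v=\alpha^n$, with known $u\equiv\alpha^{n-1}$ and $v\equiv0$ modulo $t$. It has a unique solution $s_{**}\in R$, and this solution is congruent to $\alpha$. Hence $\Psi$ maps $\tG$ bijectively onto the set of vectors with nonzero $K$-coordinate. By Lemma \ref{lem:basic} and Observation \ref{obs:embed}, the image of $P_m(x,H)$ has all three properties.
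\end{proof}

\begin{cor}\label{cor:conj}
Fix $q$, $d\ge2$ and $0<\lambda\le\frac12$. There are arbitrarily large Grassmannian posets $P$ of rank $d$ over $\F_q$, of bounded degree and with uniform weights, which are two-sided $[-\lambda,\lambda]$-local spectral expanders and $\lambda$-eposets. They satisfy $|P(d)|=O(|P(0)|)$ and contain at least a $1-\lambda$ fraction of the ambient points.

There are also arbitrarily large Grassmannian posets of rank $d$ and degree $(1/\lambda)^{O_{q,d}(1)}$ all of whose nontrivial eigenvalues, in all links, are at most $\lambda$.
\end{cor}
\begin{proof}
For the first part take $\kappa=d+\lceil\log_q(1/\lambda)\rceil$ and apply Theorem \ref{thm:KT}(2). The fraction of points is at least $1-q^{-\kappa}$. For the second part take $\kappa=d+1$. Then $k$ and $n$ depend only on $q,d$, and $Q\le2kn^2/\lambda^2$.
\end{proof}

\section{Posets with a large span and Cayley complexes}\label{sec:span}

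In this section $d=2$, $F=K$ and $n=8$. We describe a second pair with Property SZ, and embed the resulting posets in spaces of much larger dimension.

\subsection{The orthogonal family}
Index the coordinates of $K^8$ by $1,\dots,4,1',\dots,4'$. Let $H$ be the isometry group of the quadratic form $\sum_{a=1}^4z_az_{a'}$. The associated bilinear form has matrix $\Phi=\sum_a(E_{aa'}+E_{a'a})$, and $\Phi^2=1$. A subspace is \emph{totally singular} if the quadratic form vanishes on it. By Witt's theorem, which holds in every characteristic, any linear isomorphism between totally singular subspaces extends to an element of $H$.

We identify $u\wedge v$ with the alternating matrix $uv^\tr-vu^\tr$, and define
\begin{equation}\label{eq:xo}
x(\beta_1,\beta_2)=\big(e_1\wedge(\beta_1e_2+\beta_2e_3)\big)\Phi.
\end{equation}
For $h\in H$ we have $h(u\wedge v)\Phi h^{-1}=(hu\wedge hv)\Phi$. So the nonzero elements of the spaces $Y\in\Y$ are exactly the matrices $(u\wedge v)\Phi$, where $u,v$ is a basis of a totally singular plane.

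We use a standard spectral computation \cite[Chapter 2]{BV}. In a hyperbolic quadratic space of dimension $2c$ over $K$, join two distinct singular points when they are orthogonal. This graph is strongly regular of degree $k(k^{c-1}-1)(k^{c-2}+1)/(k-1)$, and its other eigenvalues are $k^{c-1}-1$ and $-k^{c-2}-1$. Choosing independent uniform generators of the two points adds only zero eigenvalues. Hence, for $c\ge3$,
\begin{equation}\label{eq:polar}
\text{a uniform ordered basis of a uniform totally singular plane has spectrum in }[-\tfrac1k,\tfrac1k].
\end{equation}

\begin{lemma}\label{lem:orth}
The pair $(x,H)$ of \eqref{eq:xo} has Property SZ with parameter $3/k$.
\end{lemma}
\begin{proof}
The span of $e_1,e_2,e_3$ is totally singular. This gives SZ.1 and, by Witt's theorem, SZ.2. In SZ.3 only $T=0$ occurs. Omitting the factor $\Phi$, the pair to consider is $(u\wedge v_1,u\wedge v_2)$, where $(u,v_1,v_2)$ is uniform among the ordered bases of totally singular three dimensional spaces.

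Let $f$ have mean zero and norm one, and put $\bar f(u)=\E[f(u\wedge v_1)\mid u]$. Given $u$, the images of $v_1,v_2$ form a uniform basis of a uniform totally singular plane in $u^\perp/Ku$, which is hyperbolic of dimension $6$. The matrix $u\wedge v_i$ depends only on $u$ and the image of $v_i$. Applying \eqref{eq:polar} for each $u$, and averaging, gives
\[\big|\E f(u\wedge v_1)f(u\wedge v_2)-\E\bar f(u)^2\big|\le1/k.\]
The composition of the adjoint of $f\mapsto\bar f$ with this map is the operator of a pair $(u,u')$, where $u'$ is a conditionally independent copy of $u$ given $u\wedge v_1$. Given $u\wedge v_1$, the vector $u$ is uniform among the nonzero vectors of its column space. So $u'\in Ku$ with probability $\frac1{k+1}$, and otherwise $(u,u')$ is distributed as in \eqref{eq:polar}, with $c=4$. It follows that $\E\bar f(u)^2\le\frac1{k+1}+\frac1k$, and the lemma follows.
\end{proof}

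\subsection{The Pfaffian embedding}
Take $m=2s$. For $g=\sum_{i<m}g_it^i\in G$, let $\hat g$ be the $8s\times8$ matrix with blocks $g_0,\dots,g_{s-1}$. Let $A_g$ be the $8s\times8s$ matrix with blocks
\[(A_g)_{ij}=\sum_{l=0}^{j}g_{i+1+l}\,\Phi\,g_{j-l}^\tr,\qquad0\le i,j<s.\]

\begin{lemma}\label{lem:update}
If $y=(u\wedge v)\Phi\in Y\in\Y$, then $A_{g(1+ty)}=A_g+\hat gu\wedge\hat gv$. In particular every $A_g$ is alternating.
\end{lemma}
\begin{proof}
Put $a=u\wedge v$. Then $y\Phi=a$, $\Phi y^\tr=-a$ and $y\Phi y^\tr=0$. The coefficients of $g(1+ty)$ are $g_i+g_{i-1}y$, where $g_{-1}=0$. Hence the $(i,j)$ block changes by
\[\sum_{l=0}^j\big(g_{i+l}\,a\,g_{j-l}^\tr-g_{i+l+1}\,a\,g_{j-l-1}^\tr\big)=g_i\,a\,g_j^\tr.\]
The last claim follows from $A_1=0$, by induction on the length of $g$ in the generators.
\end{proof}

For an alternating $8s\times8s$ matrix $A$, put $\exp(A)=\sum_J\Pf(A_J)e_J\in\bigwedge K^{8s}$. Here $J$ runs over the index sets of even size, $A_J$ is the principal submatrix, and $e_J$ is the corresponding wedge of basis vectors. We have
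\begin{equation}\label{eq:exp}
\exp(A+u\wedge v)=\exp(A)\wedge(1+u\wedge v).
\end{equation}
Indeed, over $\mathbb Q$ our sum is the usual exponential of a two-form, for which the identity is clear. Both sides are polynomials with integer coefficients, so it holds over every field.

\begin{lemma}\label{lem:dim}
The $K$-span of $\{\exp(A_g):g\in G\}$ has dimension at least $2^s$.
\end{lemma}
\begin{proof}
It suffices to find $2^s$ coordinates of $\exp(A_g)$ which are linearly independent as functions of $g$. For distinct $a,b\le4$ let $y_{ab}=(e_a\wedge e_{b'})\Phi=E_{ab}-E_{b'a'}$. The elements $1+\beta ty_{ab}$, $\beta\in K$, are among the generators of $G$. For distinct $a,b,c$ and $p,p'\in R$, the commutator of $1+py_{ac}$ and $1+p'y_{cb}$ is $1+pp'y_{ab}$, as for elementary matrices. Consequently $G$ contains all $1+\beta t^iy_{ab}$, $i\ge1$, and hence all
\[g=1+\Big(\sum_{i=1}^{2s-1}p_it^i\Big)y_{12},\qquad p_i\in K.\]
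For this element only the term $l=j$ in the definition of $A_g$ survives, and $(A_g)_{ij}=p_{i+j+1}\,e_1\wedge e_{2'}$. Let $B\subseteq\{0,\dots,s-1\}$. The Pfaffian on the coordinates $1,2'$ of the blocks in $B$ equals, up to sign, the Hankel minor
\[\delta_B=\det(p_{i+j+1})_{i,j\in B}.\]
We show that these $2^s$ functions on $K^{2s-1}$ are independent.

Give the variable $p_i$ weight $i^2$. The term of $\delta_B$ given by a permutation $\tau$ of $B$ has weight
\[\sum_{i\in B}(i+\tau(i)+1)^2=\sum_{i\in B}(2i+1)^2-\sum_{i\in B}(i-\tau(i))^2.\]
So the unique term of largest weight is the squarefree monomial $\mu_B=\prod_{i\in B}p_{2i+1}$, which determines $B$. In a nontrivial combination $\sum c_B\delta_B$, choose $B$ with $c_B\ne0$ of largest size, and subject to this with $\mu_B$ of largest weight. The combination has total degree $|B|$, and its coefficient of $\mu_B$ is $c_B$. Set the variables not in $\mu_B$ to zero, and take the alternating sum of the values over all $0,1$ assignments to the others. The result is $\pm c_B$, so the combination is not the zero function.
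\end{proof}

\begin{thm}\label{thm:span}
Let $q$ be a prime power and $0<\lambda\le\frac12$, and let $k$ be the least power of $q$ with $k\ge q^2/\lambda$. For every $s\ge1$ there is a Grassmannian poset $P$ of rank two over $\F_q$ with the following properties.
\begin{enumerate}
\item Its span has dimension $r\ge2^s$, and $|P(0)|\le k^{128s}\le r^{128\log_2k}$.
\item Its degree is at most $k^{66}$, and its weights are uniform at every level.
\item It is a two-sided $[-\lambda,\lambda]$-local spectral expander.
\end{enumerate}
\end{thm}
\begin{proof}
We have $\kappa\ge3$, $q^{2-\kappa}\le\lambda$, $3/k\le\lambda$ and $|H|\le k^{64}$. By Lemma \ref{lem:orth} and Theorem \ref{thm:SZ}, $P_{2s}(x,H)$ satisfies items 2 and 3. It has at most $|M_8(R)|=k^{128s}$ points. Define an injective map on $\tG\cup\{0\}$ by
\[\Psi(0)=0,\qquad\Psi(\alpha g)=\big(\alpha g,\ \alpha\exp(A_g)\big),\qquad\alpha\in K^\times,\ g\in G.\]
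On a flat $g(K+tY)$, Lemma \ref{lem:update} and \eqref{eq:exp} give, for $\alpha\ne0$,
\[\Psi\big(g(\alpha+ty)\big)=\Big(g(\alpha+ty),\ \exp(A_g)\wedge(\alpha+\hat g\,y\Phi\,\hat g^\tr)\Big).\]
The right hand side is linear in $(\alpha,y)$, and all nonzero vectors in a member of the poset have $\alpha\ne0$. Thus $\Psi$ is linear on each member. By Observation \ref{obs:embed} the image is an isomorphic poset, and by Lemma \ref{lem:dim} its span has dimension at least $2^s$.
\end{proof}

Finally we apply the passage from Grassmannian posets to Cayley complexes introduced in \cite{G}.

\begin{cor}\label{cor:cayley}
Let $0<\lambda\le\frac12$. For infinitely many $r$ there is a connected, translation invariant, pure three dimensional simplicial complex on $\F_2^r$, with uniform top weights, in which the nontrivial eigenvalues of all vertex links and edge links lie in $[-\lambda,\lambda]$. Every vertex has $r^{O(\log(1/\lambda))}$ neighbors, and every edge lies in $(1/\lambda)^{O(1)}$ faces.
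\end{cor}
\begin{proof}
Take $P$ from Theorem \ref{thm:span} with $q=2$, and identify its span with $\F_2^r$. Let the top faces be the sets $\{v,v+s_1,v+s_2,v+s_3\}$, where $v\in\F_2^r$ and $s_1,s_2,s_3$ is a basis of a member of $P(2)$. These are the affine bases of the cosets of top elements. The underlying graph is the Cayley graph generated by the points of $P$, so it is connected and has degree $|P(0)|$. Each edge lies in at most $12k^{66}$ top faces, and $k<8/\lambda$.

By translation it suffices to consider the links of $\{0\}$ and of $\{0,v\}$. Let $S$ be the span of this face. The top faces containing it correspond to the completions of $S$, up to order. So a random oriented edge of its link consists of the first two vectors $s_1,s_2$ of a uniform completion. Given the spaces $S_i=S+\F_2s_i$, these vectors are independent and uniform in $S_i\setminus S$. The link therefore has the eigenvalues of the pair \eqref{eq:link}, possibly with additional zeros.
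\end{proof}

\end{document}
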